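# Mixing for progressions of every length in $\mathrm{SL}_d(\mathbb F_q)$ and other groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the progression $x,xg,\dots,xg^{k-1}$ mixes in $\mathrm{SL}_d(\mathbb F_q)$, with a power-saving error term, for all $k$ and $d$ and in every characteristic. This settles a conjecture of Tao, previously known only for $k\le3$. The proof applies to the $\mathbb F_q$-points of every simply connected, absolutely almost simple group.

## 1. Introduction

For a finite group $G$ and functions $f_0,\dots,f_{k-1}:G\to\mathbb C$, put
$$\Lambda^*(f_0,\dots,f_{k-1})=\mathbb E_{g\in G}\Big|\,\mathbb E_{x\in G}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\mathbb E f_i\Big|.$$
Gowers [5] asked whether progressions mix in quasirandom groups. The best previous results, for $|f_i|\le1$, are as follows.

* For $k=3$ and $G=\mathrm{SL}_d(\mathbb F_q)$, Tao [18] proved $\Lambda^*\ll_d q^{-\min(d-1,2)/8}$. The asymptotic count of three-term progressions was extended to all nonabelian finite simple groups by Peluse [12], and to all quasirandom groups by Bhangale, Harsha and Roy [2].
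* For $k=4$ and $G=\mathrm{SL}_2(\mathbb F_q)$, Tao [18] proved a bound $o(1)$ when $g$ is restricted to the elements diagonalisable over $\mathbb F_q$. These make up about half of the group.

Tao conjectured in [18, §1] that his power-saving theorem for $\mathrm{SL}_d(\mathbb F_q)$ extends to all $k$. To my knowledge, even the bound $o(1)$ was open for $k=4$, $d=2$. We prove the conjecture.

**Theorem 1.** *For every $k\ge2$ there is $c_k\in(0,1]$ with the following property. Let $\mathbf G$ be a simply connected, absolutely almost simple algebraic group of rank $r$ over $\mathbb F_q$, for example $\mathrm{SL}_{r+1}$, and let $G=\mathbf G(\mathbb F_q)$. If $|f_i|\le1$ for all $i$, then*
$$\Lambda^*(f_0,\dots,f_{k-1})\le C_{k,r}\,q^{-c_k}.$$

The estimate passes to quotients by lifting functions. It therefore covers all finite simple groups of Lie type of bounded rank, apart from the Suzuki and Ree groups.

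Only a proportion $O_{k,r}(1/q)$ of the elements of $G$ have order less than $k$, by (G2) below. Hence:

**Corollary.** *Every subset of $G$ of density at least $C'_{k,r}q^{-c_k/k}$ contains a progression $x,xg,\dots,xg^{k-1}$ with distinct terms.*

Bounds for progression-free sets in general groups are usually obtained by passing to cosets of abelian or nilpotent subgroups; see [15]. In $\mathrm{SL}_2(\mathbb F_p)$ such subgroups have cyclic subgroups of bounded index, so Behrend's construction prevents that method from giving a power saving.

We do not compute $c_k$, and we do not settle Gowers's question for arbitrary quasirandom groups.

**Method.** The starting point is the treatment of polynomial corners by Han, Lacey and Yang [7], which follows Dong, Li and Sawin [3]. For an average involving two commuting directions, they use Cauchy–Schwarz to eliminate the unknown functions. What remains is a Gowers-type norm of an explicit algebraic kernel. The Riemann hypothesis over finite fields bounds it, outside a small "diagonal" set of parameters.

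Here the two commuting directions are left and right multiplication. The kernel is $\rho-1$, where $\rho$ detects the diagonalisable elements. Its Gowers norms are bounded in §3. The main new work is the reduction to this kernel.

1. Gowers non-uniformity along a *random* conjugate of a torus implies non-uniformity along *every* conjugate (§4).
2. Consequently, after a suitable replacement of the $f_i$, the progression count is a structured function of $g$ (§5). It is then orthogonal to $\rho-1$, so we may assume that $g$ is diagonalisable.
3. The diagonalisable case reduces to a polynomial pattern on the affine line (§6, §7).

We repeatedly replace a function by its dual function, a device called stashing by Manners [11]. Section 5 is a concatenation argument in the spirit of Tao and Ziegler [19]. Section 6 uses the degree-lowering method of Peluse [13] and Peluse–Prendiville [14].

## 2. Conventions and structured functions

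### Asymptotic language

Fix $k$ and suppose that Theorem 1 fails. For each $\nu\in\mathbb N$ there is then a rank $r_\nu$ for which $\Lambda^*\ge q^{-1/\nu}$ occurs with arbitrarily large $q$. Choose such examples with $q_\nu\to\infty$ so fast that every constant below depending only on $r_\nu$ and on fixed integers is $q_\nu^{o(1)}$. This is possible by a diagonal choice, since there are countably many such constants. The symbols $O(\cdot)$ and $\ll$ hide constants of this kind.

From now on, groups, elements and functions are sequences indexed by $\nu$. Orders of norms and lengths of words are fixed integers. Fix a nonprincipal ultrafilter on $\mathbb N$; statements are required to hold for a set of $\nu$ belonging to it. A quantity $\alpha$ is

* **tame** if $|\alpha|\le q^\varepsilon$ for every fixed $\varepsilon>0$;
* **negligible** if $|\alpha|\le q^{-c}$ for some fixed $c>0$;
* **large** if it is tame and not negligible.

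A function is tame if its supremum norm is tame. A product of finitely many large quantities is large. Our assumption says that $\Lambda^*$ is large, and we seek a contradiction.

**Averaging principle.** *Let $\alpha,\beta\ge0$ be tame functions on a finite probability space. Suppose that $\beta(\theta)$ is large for every sequence $\theta$ for which $\alpha(\theta)$ is large. If $\mathbb E\alpha$ is large, then so is $\mathbb E\beta$.*

Indeed, the set $\{\alpha\ge\frac12\mathbb E\alpha\}$ has large measure. Apply the hypothesis at a point of this set where $\beta$ is least.

### Gowers seminorms

Functions are real-valued except in §6. Let a finite abelian group $T$ act on a finite probability space $X$, preserving the measure. For $t\in T^a$ and $\omega\in\{0,1\}^a$, write $t^\omega=\prod_i t_i^{\omega_i}$. Define
$$\Delta_tu(x)=\prod_\omega u(xt^\omega),\qquad \|u\|_{T,a}^{2^a}=\mathbb E_{x,t}\Delta_tu(x),\qquad D_au(x)=\mathbb E_t\prod_{\omega\ne0}u(xt^\omega).$$
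These seminorms increase with $a$ and are at least $|\mathbb Eu|$. They satisfy
$$\langle u,D_au\rangle=\|u\|_{T,a}^{2^a},\qquad \mathbb E_{t\in T^a}\|\Delta_tu\|_{T,b}^{2^b}=\|u\|_{T,a+b}^{2^{a+b}},$$
and the Gowers–Cauchy–Schwarz inequality
$$\Big|\mathbb E_{x,t}\prod_\omega u_\omega(xt^\omega)\Big|\le\prod_\omega\|u_\omega\|_{T,a}.\tag{1}$$
If $|b_p|\le1$ and $b_p$ does not depend on $s_p$, then $a$ applications of Cauchy–Schwarz give
$$\Big|\mathbb E_x\mathbb E_{s\in T^a}\,u(xs_1\cdots s_a)\prod_{p=1}^ab_p(x,s)\Big|\le\|u\|_{T,a}.\tag{2}$$
The same proof works when the $s_p$ are uniformly distributed functions of independent variables $\sigma_p$, and $b_p(x,\sigma)$ does not depend on $\sigma_p$.

**Definition.** A tame function $F$ on $X$ is **$a$-structured** if, for every tame $u$ with $\langle u,F\rangle$ large, $\|u\|_{T,a}$ is large.

This property is preserved by increasing $a$, by adding a tame constant, and by adding a tame function of negligible $L^2$ norm.

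A map $\pi:\Omega\to X$ of finite probability spaces is **dominated** if its law is a sum $m_1+m_2$ of positive measures, where $m_1$ has tame density on $X$ and $m_2$ has negligible mass.

**Lemma 2.**

(a) *A product of finitely many $a$-structured functions is $a$-structured.*

(b) *Let $F$ be tame on $X\times\Omega$, with $T$ acting trivially on $\Omega$. If $F(\cdot,\theta)$ is $a$-structured for every $\theta$, then $F$ is $a$-structured. If $F$ is $a$-structured, then so is $\mathbb E_\theta F(\cdot,\theta)$.*

(c) *Let $F$ be $a$-structured on $X$, let $\pi:\Omega\to X$ be dominated, and let $u$ be tame on $\Omega$. If $\langle u,F\circ\pi\rangle$ is large, then $\langle u,(D_av)\circ\pi\rangle$ is large for some tame $v$. If $T$ also acts on $\Omega$, preserving the measure, and $\pi$ is equivariant, then $F\circ\pi$ is $a$-structured.*

*Proof.* (c) Push forward the signed measure with density $u$, and discard the part corresponding to $m_2$. This gives a tame $v$ such that $\langle u,\Phi\circ\pi\rangle-\langle v,\Phi\rangle$ is negligible for every tame $\Phi$. Taking $\Phi=F$ shows that $\|v\|_{T,a}$ is large. Now take $\Phi=D_av$. In the equivariant case $(D_av)\circ\pi=D_a(v\circ\pi)$, so $\|u\|_{T,a}$ is large by (1).

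(a) Suppose that $\langle u,F_1F_2\rangle$ is large. Two applications of (c), with $\pi$ the identity, show that some $\langle u,D_av_1\,D_av_2\rangle$ is large. As in Green and Tao [6], write
$$D_av_1(x)\,D_av_2(x)=\mathbb E_{s\in T^a}\mathbb E_{t\in T^a}\prod_{\omega\neq0}v_1(xt^\omega)\,v_2(xt^\omega s^\omega),$$
and apply (1) for each $s$.

(b) The first assertion follows from the averaging principle. For the second, use test functions that do not depend on $\theta$. ∎

## 3. The group and the algebraic kernel

Write $\mathbb F=\mathbb F_q$. We use the following standard facts, valid when $q$ is sufficiently large in terms of $r$. For the structure theory see [10, 16, 17].

**(G1)** The group $G$ is quasisimple, its centre has order $O(1)$, and $\log|G|\ll\log q$. Every nontrivial irreducible complex representation has dimension $\gg q$ [8]. Hence, by [5, 1], if $\mathbb Ev=0$ then
$$\mathbb E_x\big|\mathbb E_z\,u(z)v(x^{-1}z)\big|^2\ll q^{-1}\|u\|_2^2\|v\|_2^2.\tag{3}$$

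**(G2)** All but a proportion $O(1/q)$ of $G$ is regular semisimple. Each such element lies in a unique maximal torus, which is defined over $\mathbb F$. The maximal $\mathbb F$-tori $\mathbf T$ form $O(1)$ classes under $G$. The group $A=\mathbf T(\mathbb F)$ is abelian, is generated by at most $r$ elements, and has order at least $(q-1)^r$. It has index $O(1)$ in $N_G(\mathbf T)$, and all but a proportion $O(1/q)$ of its elements are regular.

For a subgroup $T\le A$ of index $O(1)$, let $\mu_T$ be the law of $y^{-1}ty$ with $y\in G$ and $t\in T$ uniform. By (G2),
$$\mu_T(g)\ll|G|^{-1}\ \text{ for regular semisimple }g,\qquad \mu_T(\text{all other elements})\ll q^{-1}.\tag{4}$$
Also $\mu_A(g)\ge|G|^{-1}$ whenever $g$ is conjugate to an element of $A$.

**(G3)** There is a maximal $\mathbb F$-torus $\mathbf T_0$ contained in a Borel subgroup defined over $\mathbb F$. Put $A_0=\mathbf T_0(\mathbb F)$. The highest root $\alpha$ is defined over $\mathbb F$. Its root subgroup $R=\{\mathsf u(\lambda):\lambda\in\mathbb F\}\cong(\mathbb F,+)$ satisfies
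$$t\,\mathsf u(\lambda)\,t^{-1}=\mathsf u(\alpha(t)\lambda)\qquad(t\in A_0),$$
and $\alpha(A_0)$ contains all nonzero squares.

**(G4)** Let $W$ be the Weyl group and $\chi:\mathbf G\to\mathbf T_0/W$ the Steinberg map. On the open set $\mathbf G^{\rm reg}$ of regular elements, not necessarily semisimple, $\chi$ is smooth and surjective, and each geometric fibre is a single conjugacy class. The variety
$$Y=\{(g,t)\in\mathbf G^{\rm reg}\times\mathbf T_0:\chi(g)=\chi(t)\}$$
is finite over $\mathbf G^{\rm reg}$. Over the regular semisimple locus it is geometrically an étale Galois cover with group $W$. The complement $\mathcal Z$ of that locus in $\mathbf G$ is a conjugation-invariant hypersurface. If $g\in G$ is regular semisimple, $t\in A_0$ and $\chi(g)=\chi(t)$, then $g$ and $t$ are conjugate in $G$.

For $\mathrm{SL}_d$, the group $A_0$ is the diagonal subgroup, $\mathsf u(\lambda)=1+\lambda E_{1d}$, and $\chi$ is the characteristic polynomial. The cover $Y$ records an ordering of the eigenvalues.

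Define
$$\rho(g)=\#\{t\in A_0:\chi(t)=\chi(g)\}\le|W|.$$
The next lemma is our analogue of the kernel estimate in [7]. Compare also the bounds of Fouvry, Kowalski and Michel [4] for Gowers norms of trace functions.

**Lemma 3.** *If $z_1,\dots,z_l\in G$ and $z_i^{-1}z_j$ is noncentral for all $i\ne j$, then*
$$\mathbb E_g\prod_{i=1}^l\rho(gz_i)=1+O(q^{-1/2}).$$
*Consequently, for any $T$ as in (4) acting by right multiplication, and any fixed $b$, the seminorm $\|\rho-1\|_{T,b}$ is negligible.*

*Proof.* Work first over $\overline{\mathbb F}$. The projection $Y\to\mathbf T_0$ is smooth and surjective with irreducible fibres, so $Y$ is smooth and irreducible. Its function field $\mathcal L$ is Galois over $\mathcal K=\overline{\mathbb F}(\mathbf G)$, with group $W$.

A reflection in $W$ fixes the kernel of its root pointwise. It therefore fixes pointwise a divisor of $Y$ lying over a component of $\mathcal Z$, and so belongs to the inertia group of that divisor. Reflections generate $W$. Hence every nontrivial Galois subextension of $\mathcal L/\mathcal K$ ramifies along some component of $\mathcal Z$.

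Each component $\mathcal Z'$ of $\mathcal Z$ is conjugation-invariant, because $\mathbf G$ is connected. Its stabiliser under right multiplication is a proper closed normal subgroup, and so is finite. For any component $\mathcal Z''$, the set $\{z:\mathcal Z'z=\mathcal Z''\}$ is thus finite and conjugation-invariant, hence central. It follows that no two of the hypersurfaces $\mathcal Zz_i^{-1}$ share a component.

Let $\mathcal L_i$ be the pullback of $\mathcal L$ under $g\mapsto gz_i$. The compositum $\mathcal L_1\cdots\mathcal L_{i-1}$ is unramified along every component of $\mathcal Zz_i^{-1}$. Its intersection with $\mathcal L_i$ is therefore $\mathcal K$, so the Galois extensions $\mathcal L_i$ are linearly disjoint. Hence
$$\{(g,t_1,\dots,t_l):\ gz_i\notin\mathcal Z,\ \chi(t_i)=\chi(gz_i)\text{ for all }i\}$$
is geometrically irreducible, of dimension $\dim\mathbf G$. It is defined over $\mathbb F$ by $O(1)$ conditions of degree $O(1)$ in $O(1)$ variables. By the Lang–Weil theorem [9] it has $(1+O(q^{-1/2}))|G|$ rational points. The excluded $g$ form a proportion $O(1/q)$ of $G$, which proves the first assertion.

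For all but a proportion $O(1/q)$ of $t\in T^b$, the elements $t^\omega$ are distinct modulo the centre. For these $t$, expanding the product gives $\mathbb E_g\prod_\omega(\rho(gt^\omega)-1)=O(q^{-1/2})$. ∎

## 4. From a random torus to every torus

In §4 and §5, fix a subgroup $T$ as in (4). Subgroups act on $G$ by right multiplication unless we say otherwise.

A **random $n$-frame** is a tuple $h\in S^n$, where $S$ is a uniformly random conjugate of $T$ and $h$ is uniform in $S^n$. For $\omega\ne0$, the element $h^\omega$ has law $\mu_T$. The law of $h$ is invariant under inversion of its coordinates and under conjugation. In particular, for fixed $z,z'\in G$,
$$(zz'h^\omega)_\omega\quad\text{and}\quad(zh^\omega z')_\omega\quad\text{have the same law.}\tag{5}$$
Define
$$\|f\|_{{\rm av},n}^{2^n}=\mathbb E_S\|f\|_{S,n}^{2^n}=\mathbb E_{x,h}\prod_\omega f(xh^\omega)=\mathbb E_{x,h}\prod_\omega f(h^\omega x).$$
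By Hölder's inequality, (1) also holds for random frames and these averaged seminorms.

**Proposition 4.** *Put $m(1)=1$ and $m(n+1)=n+1+2m(n)$. If $f$ is tame and $\|f\|_{{\rm av},n}$ is large, then $\|f\|_{S,m(n)}$ is large for every conjugate $S$ of $T$.*

*Proof.* For $n=1$, (3) and (4) show that $\|f\|_{{\rm av},1}^2-(\mathbb Ef)^2$ is negligible, and $|\mathbb Ef|\le\|f\|_{S,1}$.

Assume the result for $n$, and write $m=m(n)$. Applying it to $f(x^{-1})$ gives the same result for the left action of $S$. The averaged seminorm depends only on the conjugacy class of $T$, so it suffices to prove the case $n+1$ for $S=T$.

Let $X$ be the quotient of $G\times G$ by the relation $(xt,y)\sim(x,ty)$, $t\in T$, with the uniform measure. The group $T$ acts on $X$ by
$$(x,y)\cdot t=(xt,y)=(x,ty).$$
For $z\in G$, the maps $(x,y)\mapsto(zx,y)$ and $(x,y)\mapsto(x,yz)$ commute with this action. They therefore preserve the class of $a$-structured functions.

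**Claim.** *If $f$ is tame and $\|f\|_{{\rm av},n+1}$ is large, there is a tame $F$ on $G$ such that $\langle f,F\rangle$ is large and $(x,y)\mapsto F(xy)$ is $m(n+1)$-structured on $X$.*

Steps 1–3 prove the claim. Normalise so that $|f|\le1$.

*Step 1: a positive operator.* Let $h$ be a random $(n+1)$-frame. Let $\prod'$ denote the product over all $\omega\in\{0,1\}^{n+1}$ other than $0$ and $(0,\dots,0,1)$. Define
$$K\phi(z)=\mathbb E_h\,\phi(zh_{n+1}){\prod}'f(zh^\omega)=\mathbb E_{z'\in G}\,\kappa(z,z')\phi(z').$$
The kernel satisfies $|\kappa(z,z')|\le|G|\,\mu_T(z^{-1}z')$.

For $h\in S^n$, put $\phi_h(z)=\phi(z)\prod_{0\ne\omega\in\{0,1\}^n}f(zh^\omega)$. Let $\Pi_S$ be the orthogonal projection given by averaging over right translations by $S$. Then
$$\langle K\phi,\phi'\rangle=\mathbb E_S\mathbb E_{h\in S^n}\langle\Pi_S\phi_h,\Pi_S\phi'_h\rangle,$$
so $K$ is self-adjoint and positive semidefinite. Also $\langle Kf,f\rangle=\|f\|_{{\rm av},n+1}^{2^{n+1}}$. Set $F=K^3f$. By the spectral theorem and Hölder's inequality,
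$$\langle f,F\rangle\ge\langle Kf,f\rangle^3,$$
which is large.

*Step 2: two lifts of $K$ that preserve structure.* For a function $U$ on $X$, define
$$K_1U(x,y)=\mathbb E_h\,U(h_{n+1}x,y){\prod}'f(h^\omega xy)=\mathbb E_{z'}\kappa(xy,z')\,U(z'y^{-1},y),$$
$$K_2U(x,y)=\mathbb E_h\,U(x,yh_{n+1}){\prod}'f(xyh^\omega)=\mathbb E_{z'}\kappa(xy,z')\,U(x,x^{-1}z').$$
The second formula for $K_1$ uses (5). Both $K_1U$ and $K_2U$ are well defined on $X$. We show that if $U$ is $a$-structured, then both are $(a+m)$-structured.

Suppose that $V$ is tame and $\langle V,K_1U\rangle$ is large. Fix the conjugate $S$ from which $h$ is drawn, and fix $h_{n+1}$. Apply (1) in $h_1,\dots,h_n$, for the left action of $S$ on $x$. The function at the vertex $0$ is $V(x,y)U(h_{n+1}x,y)$, and the others are bounded by $1$. By Hölder's inequality,
$$\mathbb E_h\,\mathbb E_{x,y}\prod_{\omega\in\{0,1\}^n}V(h^\omega x,y)\prod_{\omega\in\{0,1\}^n}U(h_{n+1}h^\omega x,y)$$
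is large. For each $h$, the second product is $a$-structured by Lemma 2(a). By the averaging principle,
$$\mathbb E_h\Big\|\prod_{\omega\in\{0,1\}^n}V(h^\omega\,\cdot,\cdot)\Big\|_{T,a}^{2^a}=\mathbb E_{t\in T^a}\mathbb E_y\big\|(\Delta_tV)(\cdot,y)\big\|_{{\rm av},n}^{2^n}$$
is large. The equality holds because left and right multiplication commute. The induction hypothesis and the averaging principle now show that
$$\mathbb E_{t\in T^a}\mathbb E_y\big\|(\Delta_tV)(\cdot,y)\big\|_{T,m}^{2^m}=\|V\|_{T,a+m}^{2^{a+m}}$$
is large, as required.

For $K_2$, the same argument, with $S$ acting on the right of $y$, shows that $\mathbb E_{t,x}\|(\Delta_tV)(x,\cdot)\|_{{\rm av},n}^{2^n}$ is large. Apply the left-handed induction hypothesis. Since $(x,ty)=(x,y)\cdot t$, it again follows that $\|V\|_{T,a+m}$ is large.

*Step 3: applying both lifts.* The function
$$B(x,y)=\mathbb E_{t\in T^{n+1}}\prod_{\omega\ne0}f(xt^\omega y)$$
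is $(n+1)$-structured on $X$, by (1). By Step 2, $K_2K_1B$ is $m(n+1)$-structured.

Put $B_z(y)=B(zy^{-1},y)$. Then $\mathbb E_yB_z(y)=Kf(z)$. Writing $z=xy$, we obtain
$$K_2K_1B(x,y)-F(z)=\mathbb E_{z''}\mathbb E_{z'}\,\kappa(z,z')\kappa(z',z'')\,\big(B_{z''}-\mathbb EB_{z''}\big)(x^{-1}z').$$
Replace $\kappa(z,z')$ by zero whenever $z^{-1}z'$ is not regular semisimple, and likewise for $\kappa(z',z'')$. By (4), the resulting kernel is tame, and the right side changes by $O(1/q)$ uniformly.

The variables $x$ and $z$ are independent and uniform. For fixed $z$ and $z''$, inequality (3) bounds the $L^2$ norm in $x$ of the inner average by $O(q^{-1/2})$. Hence $K_2K_1B(x,y)-F(xy)$ has negligible $L^2$ norm on $X$. This proves the claim.

*Step 4: conclusion.* Let $u$ be tame with $\|u\|_{{\rm av},n+1}$ large. Then
$$\mathbb E_{x,h}\,u(x)\prod_{\omega\ne0}F_\omega(xh^\omega)\tag{6}$$
is large when every $F_\omega$ equals $u$. We replace the $F_\omega$ one at a time.

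Write (6) as $\langle F_\omega,d\rangle$, where the tame function $d$ is determined by the other functions. Then $\|d\|_2^2$ is large. It equals the value of (6) with $d$ in place of $F_\omega$, so $\|d\|_{{\rm av},n+1}$ is large by (1). Replace $F_\omega$ by the function that the claim provides for $d$. The average (6) remains large.

After these replacements, every $F_\omega(xy)$ is $m(n+1)$-structured on $X$. Let $T$ act on pairs $(x,h)$ by $(x,h)\cdot t=(xt,h)$. For $\omega\neq0$, the map $(x,h)\mapsto(x,h^\omega)\in X$ is equivariant, and it is dominated by (4). By Lemma 2(c) and (a), the product in (6) is an $m(n+1)$-structured function of $(x,h)$. Thus $\|u\|_{T,m(n+1)}$ is large. ∎

## 5. Structure along words

Call a function on $G$ **$a$-rigid** if it is $a$-structured for the right action of every conjugate of $T$. Right translates of $a$-rigid functions are $a$-rigid.

**Lemma 5.**

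(a) *Let $F$ be tame. Suppose that $\|u\|_{{\rm av},n}$ is large for every tame $u$ with $\langle u,F\rangle$ large. Then $F$ is $m(n)$-rigid.*

(b) *Let $F$ be $a$-rigid, let $u$ be tame, and let $\langle u,F\rangle$ be large. Then $\langle u,F'\rangle$ is large for some function of the form*
$$F'(z)=\mathbb E_h\prod_{\omega\ne0}F_\omega(zh^\omega),$$
*where $h$ is a random $a$-frame and every $F_\omega$ is $m(a)$-rigid.*

*Proof.* Part (a) is immediate from Proposition 4.

In (b), $\|u\|_{S,a}$ is large for every sequence $S$, so $\|u\|_{{\rm av},a}$ is large. Thus $\langle u,F'\rangle$ is large when all $F_\omega=u$. For each $\omega$ in turn, write this quantity as $\langle F_\omega,d\rangle$. By (1) and part (a), $d$ is $m(a)$-rigid. Replacing $F_\omega$ by $d$ changes the quantity to $\|d\|_2^2$, which is large. ∎

**Proposition 6.** *For all $a,l$ there is $b=b(a,l)$ with the following property. Let $F$ be $a$-rigid, and let*
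$$w(g)=g^{\varepsilon_1}z_1\cdots g^{\varepsilon_l}z_l,\qquad \varepsilon_i=\pm1,\quad z_i\in G.$$
*Then for every conjugate $S$ of $T$, the function $(x,g)\mapsto F(xw(g))$ is $b$-structured on $G\times G$ for the action $(x,g)\cdot s=(x,gs)$.*

*Proof.* We use induction on $l$, for all $a$ at once. For $l=0$ the function is invariant, hence $1$-structured.

For $l\ge1$, absorb $z_l$ into $F$ and write $w(g)=w'(g)g^\varepsilon$. Suppose that $V$ is tame and that
$$\mathbb E_{x,g}V(x,g)F(xw(g))$$
is large. It suffices to show that $\mathbb E_x\|V(x,\cdot)\|_{{\rm av},N}^{2^N}$ is large for some $N=N(a,l)$. Proposition 4 and the averaging principle then give the result with $b=m(N)$.

Our average is the inner product of $F$ with a tame function. Apply Lemma 5(b) to $F$, and then to each of the resulting $F_\omega$ in turn. If $\varepsilon=-1$, use (5) to move the outer frame to the left of $g^{-1}$, and invert its coordinates. We find that $\mathbb E_SJ(S)$ is large, where
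$$J(S)=\mathbb E_{x,g}\,\mathbb E_{h\in S^a}\,\mathbb E_{(y_i)}\;V(x,g)\prod_{i\in I}F_i\big(xw'(g)\,(gh^{\omega_i})^\varepsilon y_i\big).$$
Here $|I|$ depends only on $a$, each $\omega_i$ is nonzero, and each $F_i$ is $m(m(a))$-rigid. The tuple $(y_i)$ comes from the inner frames. It is independent of $(x,g,S,h)$, and each $y_i$ has law $\mu_T$.

Fix a sequence $S$ for which $J(S)$ is large. Let $S$ act on the middle coordinate of $G^3$. By the induction hypothesis and Lemma 2(b), the functions
$$\Psi_i(x,g,z)=F_i(xw'(g)z)$$
are $b'$-structured, where $b'=b(m(m(a)),l-1)$. In $J(S)$, the function $\Psi_i$ is evaluated at $(x,g,(gh^{\omega_i})^\varepsilon y_i)$. This map to $G^3$ is dominated, by (4) applied to $y_i$. So Lemma 2(c) allows us to replace each $\Psi_i$ in turn by some $D_{b'}U_i$ with $U_i$ tame. Hence
$$\mathbb E\;V(x,g)\prod_{i\in I}\ \prod_{0\ne\eta\in\{0,1\}^{b'}}U_i\big(x,\ g\,t_i^\eta,\ (gh^{\omega_i})^\varepsilon y_i\big)\tag{7}$$
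is large, where the $t_i\in S^{b'}$ are further independent uniform variables.

Let $N=|I|(2^{b'}-1)$ be the number of pairs $p=(i,\eta)$. For each $p$, choose one coordinate of $t_i$ in the support of $\eta$, and one coordinate of $h$ in the support of $\omega_i$. For $s\in S$, let $\tau_p(s)$ replace $g$ by $gs$ and multiply these two coordinates by $s^{-1}$. These transformations commute and preserve the measure. Moreover, $\tau_p(s)$ leaves the $p$-th factor of (7) unchanged.

Apply $\prod_p\tau_p(s_p)$ to the variables in (7), and average over the $s_p\in S$. The function $V$ becomes $V(x,g\prod_ps_p)$, while the $p$-th factor does not depend on $s_p$. By (2), $\|V\|_{S,N}$ is large.

By the averaging principle,
$$\mathbb E_S\|V\|_{S,N}^{2^N}=\mathbb E_x\|V(x,\cdot)\|_{{\rm av},N}^{2^N}$$
is large, as required. ∎

## 6. A pattern on the affine line

**Lemma 7.** *Fix $b\ge2$. Let $H\le\mathbb F^\times$ have index $O(1)$, and let $\phi:\mathbb F\to\mathbb R$ be tame with mean zero. Then*
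$$\mathbb E_{x,z\in\mathbb F}\,\mathbb E_{y\in H^b}\prod_{\omega\in\{0,1\}^b}\phi(x+zy^\omega)$$
*is negligible.*

This is a variant of the theorem in [13]. We include a proof valid in every characteristic. In this section functions may be complex-valued. The symbols $\Delta_t$ and $U^s$ denote the usual multiplicative derivatives and Gowers norms, with complex conjugates at the odd vertices.

*Proof.* Let $e$ be the index of $H$. For real $\theta$ on $\mathbb F^\times$,
$$0\le\mathbb E_{z\in\mathbb F^\times,\,y\in H^b}\prod_\omega\theta(zy^\omega)=e^b\sum_{C\in\mathbb F^\times/H}\|\theta1_C\|_{U^b(\mathbb F^\times)}^{2^b}\le e^{b+1}\|\theta\|_{U^b(\mathbb F^\times)}^{2^b}.$$
The last inequality follows by expanding $1_C$ in characters, since multiplication by a character preserves the $U^b$ norm. Apply this with $\theta=\phi(x+\cdot)$. Zero values of $z$ or $y_i$ contribute negligibly, so it suffices to treat the average in which $y$ ranges over $\mathbb F^b$.

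Let $\mathcal M$ be the set of monomials $zy^\omega$, and let $\psi$ be a nontrivial additive character of $\mathbb F$. For nonempty $I\subseteq\mathcal M$, for $Q$ in the $\mathbb F$-span of $\mathcal M$, and for tame functions $f_P$, put
$$\Lambda_{I,Q}=\mathbb E_{x,z,y}\,\psi(Q)\prod_{P\in I}f_P(x+P),\qquad L_I=\operatorname{span}\{P-P':P,P'\in I\}.$$
We prove the following by induction on $|I|$. The case $I=\mathcal M$, $Q=0$ gives the lemma.

> If $\Lambda_{I,Q}$ is large, then $Q\in L_I$. If in addition $Q=0$, then every $\mathbb Ef_P$ is large.

We may assume that $|f_P|\le1$. If $I=\{P\}$, then $\Lambda_{I,Q}=\mathbb Ef_P\cdot\mathbb E\psi(Q)$. Write $Q=zQ'(y)$. Then $\mathbb E\psi(Q)=\mathbb P(Q'(y)=0)$, which is at most $b/q$ unless $Q=0$. This proves the base case.

Now let $|I|\ge2$, and let $P,P'\in I$ be distinct.

*When $f_P$ is a character.* If $f_P(x)=\psi(\xi x)$, then $\Lambda_{I,Q}$ is an average of the form $\Lambda_{I\setminus\{P\},\,Q+\xi(P-P')}$, with $f_{P'}$ multiplied by $\psi(\xi\,\cdot)$. The induction hypothesis gives:

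$(\dagger)$ If $f_P=\psi(\xi\,\cdot)$ and $\Lambda_{I,Q}$ is large, then $Q\in L_I$. If also $Q=0$, then $\xi=0$ and $\mathbb Ef_{P'}$ is large.

*Initial control.* Say that $U^s$ *controls* if, for all $Q$ and all tame functions, largeness of $\Lambda_{I,Q}$ forces every $\|f_M\|_{U^s}$, $M\in I$, to be large.

For all but a proportion $O(1/q)$ of $y$, the values $y^\omega$ are distinct. Fix such a $y$, and write each $M\in I$ as $c_Mz$. Substitute
$$z\mapsto z+\sum_{M\ne P}s_M,\qquad x\mapsto x+s_*-\sum_{M\ne P}c_Ms_M.$$
For $M\neq P$, the factor $f_M$ is independent of $s_M$. The phase is independent of $s_*$. All the new variables occur with nonzero coefficients in the argument of $f_P$. By (2), $U^{|I|}$ controls.

*Lowering the degree.* Suppose that $U^s$ controls, with $s\ge3$, and that $\Lambda_{I,Q}$ is large. Put
$$\Gamma_{z,y}(x)=\psi(Q)\prod_{M\in I\setminus\{P\}}f_M(x+M-P),\qquad d=\mathbb E_{z,y}\Gamma_{z,y}.$$
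Then $\Lambda_{I,Q}=\mathbb E(f_Pd)$. Replacing $f_P$ by $\bar d$ gives the large value $\|d\|_2^2$, so $\|d\|_{U^s}$ is large.

For $|\theta|\le1$ we have $\|\theta\|_{U^2}^4\le\max|\hat\theta|^2$. Hence there are frequencies $\xi(t)$ and unimodular numbers $\lambda(t)$ such that
$$\mathbb E_{t\in\mathbb F^{s-2}}\,\mathbb E_x\,\lambda(t)\,\psi(\xi(t)x)\,\Delta_td(x)$$
is large. In $\Delta_td$, expand only the factor at the vertex $(1,\dots,1)$ as an average of the $\Gamma_{z,y}$. For fixed $x,z,y$, each other factor omits some $t_i$. Applying Cauchy–Schwarz once in each $t_i$ removes those factors and duplicates $t$ into $t^0,t^1$. After a translation of $x$, we find that
$$\mathbb E_{t^0,t^1}\Big|\mathbb E_{x,z,y}\,\psi(\xi'x)\,\Delta_{t^1-t^0}\Gamma_{z,y}(x)\Big|$$
is large, where $\xi'$ depends only on $t^0,t^1$. This is the dual–difference interchange of [14].

Since $s\ge3$, the factor $\psi(Q)$ cancels. The inner average is thus $\Lambda_{I,0}$, with a character at $P$ and with $\Delta_{t^1-t^0}f_M$ at each other $M$. By $(\dagger)$ and the averaging principle,
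$$\mathbb E_{t\in\mathbb F^{s-2}}|\mathbb E\,\Delta_tf_{P'}|^2=\|f_{P'}\|_{U^{s-1}}^{2^{s-1}}$$
is large. As $P'$ was arbitrary, $U^{s-1}$ controls. By iteration, $U^2$ controls.

*Conclusion.* If $\Lambda_{I,Q}$ is large, then $\|d\|_{U^2}$ is large, so $d$ has a large Fourier coefficient. By $(\dagger)$, $Q\in L_I$.

If $Q=0$, then $(\dagger)$ shows that the largest Fourier coefficient of $d_0=d-\mathbb Ed$ is negligible. So $\|d_0\|_{U^2}$ is negligible. The value of $\Lambda_{I,0}$ with $\overline{d_0}$ at $P$ is $\|d_0\|_2^2$, and this is negligible because $U^2$ controls. Hence $\Lambda_{I,0}-\mathbb Ef_P\,\mathbb Ed$ is negligible, and $\mathbb Ef_P$ is large. ∎

## 7. Proof of Theorem 1

For $A$ as in (G2), put $T_A=\{g^{k!}:g\in A\}$. This subgroup has index at most $(k!)^r$ in $A$.

**Lemma 8.** *Take $T=T_A$. For every $j$,*
$$\mathbb E_{g\sim\mu_A}\Big|\mathbb E_x\prod_{i=0}^{k-1}f_i(xg^i)\Big|\le\|f_j\|_{{\rm av},k}\prod_{i\ne j}\|f_i\|_\infty.$$

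*Proof.* Normalise so that $|f_i|\le1$ for $i\ne j$. For a conjugate $A'$ of $A$, write the average over $g\in A'$ as
$$\mathbb E_{x\in G,\,g\in A'}\,\epsilon(g)\prod_if_i(xg^{i-j}),\qquad \epsilon(g)=\pm1.$$
Take independent uniform $s_*\in T_{A'}$ and $\sigma_l\in A'$ for $l\neq j$. Put $s_l=\sigma_l^{k!/(j-l)}$, and substitute
$$g\mapsto g\prod_{l\ne j}s_l,\qquad x\mapsto xs_*\prod_{l\ne j}s_l^{\,j-l}.$$
The argument of $f_i$ becomes $xg^{i-j}s_*\prod_{l\neq j}s_l^{\,i-l}$, which is independent of $\sigma_i$ when $i\ne j$. The sign is independent of $s_*$. The argument of $f_j$ is $xs_*\prod_{l\neq j}\sigma_l^{k!}$. By (2), the average is at most $\|f_j\|_{T_{A'},k}$. Now average over $A'$ and use Hölder's inequality. ∎

**Proposition 9.** *Take $T=T_{A_0}$. If $f$ is tame and has mean zero, then $\|f\|_{{\rm av},n}$ is negligible for every fixed $n$.*

*Proof.* The function $F(x)=\mathbb E_h\prod_{\omega\ne0}f(xh^\omega)$ is $m(n)$-rigid, by (1) and Lemma 5(a). It satisfies $\langle f,F\rangle=\|f\|_{{\rm av},n}^{2^n}$. So it suffices to show that $\|F-\mathbb EF\|_2$ is negligible.

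Let $\Pi_g$ denote averaging over right translations by $gRg^{-1}$, and put $F_g=F-\Pi_gF$. Since $T$ normalises $R$, we have $F_{gt}=F_g$ for $t\in T$. For $z\in\mathbb F$, define
$$V_z(x,g)=\phi_{x,g}(z)=F_g\big(xg\,\mathsf u(z)g^{-1}\big).$$
Each $\phi_{x,g}$ has mean zero on $\mathbb F$. For every $z$,
$$\mathbb E_{x,g}\,V_z(x,g)\,F\big(xg\,\mathsf u(z)g^{-1}\big)=\mathbb E_g\|F_g\|_2^2.\tag{8}$$
By Proposition 6, the second factor on the left is $b$-structured for the action of $T$ on $g$, for some fixed $b\ge2$.

The subgroup $H=\alpha(T)$ has index $O(1)$ in $\mathbb F^\times$, and $V_z(x,gt)=\phi_{x,g}(\alpha(t)z)$. Replacing $x$ by $xg\,\mathsf u(\lambda)g^{-1}$ and averaging over $\lambda\in\mathbb F$ gives
$$\mathbb E_z\|V_z\|_{T,b}^{2^b}=\mathbb E_{x,g}\ \mathbb E_{\lambda,z\in\mathbb F}\,\mathbb E_{y\in H^b}\prod_\omega\phi_{x,g}(\lambda+zy^\omega).$$
This is negligible, by Lemma 7 applied to the pair $(x,g)$ that maximises the inner average. Choose $z$ for which $\|V_z\|_{T,b}$ is negligible. Then (8) shows that $\mathbb E_g\|F_g\|_2^2$ is negligible.

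By Schur's lemma, $\mathbb E_g\Pi_g$ acts on an irreducible representation $E$ as the scalar $\dim E^R/\dim E$. Since $G$ is quasisimple, the conjugates of $R$ generate it. Some $L\le\log_2|G|$ of them already do so, because each new conjugate needed at least doubles the subgroup generated. If $E$ is nontrivial, the fixed spaces of these $L$ conjugates intersect in zero, so $\operatorname{codim}E^R\ge(\dim E)/L$. Therefore
$$\|F-\mathbb EF\|_2^2\le L\,\big\langle(1-\mathbb E_g\Pi_g)F,F\big\rangle=L\,\mathbb E_g\|F_g\|_2^2.$$
As $L$ is tame, this is negligible. ∎

**Completion of the proof.** We assumed in §2 that $\Lambda^*$ is large. Split each function into real and imaginary parts, and each part into its mean and a function of mean zero. We obtain tame real functions $f_i$ and an index $j$ such that $\mathbb Ef_j=0$ and
$$\mathbb E_g\Big|\mathbb E_x\prod_if_i(xg^i)\Big|$$
is large. By (G2) and the lower bound for $\mu_A$ stated after (4), there are a torus $A$ and signs $\epsilon(g)$ for which
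$$\mathbb E_{g\sim\mu_A}\,\epsilon(g)\,\mathbb E_x\prod_if_i(xg^i)\tag{9}$$
is large. Work with $T=T_A$.

For each $i$ in turn, write (9) as $\langle f_i,d_i\rangle$. By Lemmas 8 and 5(a), $d_i$ is $m(k)$-rigid. If $i\ne j$, replace $f_i$ by $F_i=d_i$. If $i=j$, replace it by $F_j=d_j-\mathbb Ed_j$. In both cases (9) equals $\langle f_i,F_i\rangle$ before the replacement and $\|F_i\|_2^2$ after it, so it stays large. At the end, all the $F_i$ are $m(k)$-rigid and $\mathbb EF_j=0$.

Put
$$\Theta(g)=\Big(\mathbb E_x\prod_iF_i(xg^i)\Big)^2.$$
Since (9) is large, (4) shows that $\mathbb E_{g\in G}\Theta(g)$ is large. By Proposition 6 and Lemma 2(a),(b), the function $\Theta$ is $b$-structured for $T$, for some fixed $b$. By Lemma 3, $\langle\rho-1,\Theta\rangle$ is negligible. Hence $\mathbb E_g\,\rho(g)\Theta(g)$ is large.

Every regular semisimple $g$ with $\rho(g)>0$ is conjugate into $A_0$, and so satisfies $\mu_{A_0}(g)\ge|G|^{-1}$. Since $\rho$ is tame, $\mathbb E_{g\sim\mu_{A_0}}\Theta(g)$ is large. Lemma 8, applied now to $A_0$, shows that $\|F_j\|_{{\rm av},k}$ is large for $T=T_{A_0}$. But $F_j$ has mean zero, so this contradicts Proposition 9. Theorem 1 follows. ∎
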